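\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[Non-simply connected Calabi-Yau threefolds]{On the global moduli of non-simply connected Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
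We prove that the Hodge line bundle has finite order on the moduli stack of every polarized Calabi-Yau threefold that is not simply connected. The Weil-Petersson metric therefore has a global K\"ahler potential, and the coarse moduli space is quasi-affine. By following the trivialization to the boundary we show that, when $h^{2,1}\geq 21$, every deck transformation acquires a fixed point along a divisor at finite distance. It follows that a Calabi-Yau threefold whose fundamental group is normally generated by $r$ elements, and which has at least $20+r$ moduli, is joined to a simply connected one by at most $r$ geometric transitions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The moduli stack $M_X$ of a polarized Calabi-Yau threefold $X$ is smooth of dimension $h^{2,1}(X)$, and its local geometry is governed by the periods of the holomorphic three-form. Much of its global geometry is governed by the Hodge line bundle $\lambda$, with fiber $H^0(X,\omega_X)$, whose curvature is the Weil-Petersson form.

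An argument from conformal field theory \cite{KS} predicts that this form has a global K\"ahler potential. Donagi, Macerato and Sharpe \cite{DMS} tested the prediction on ten families of toroidal orbifolds. They found in each case that $\lambda$ has finite order, and asked whether this is always so. Flatness of $\lambda$ is conjectured in \cite{Sh19}; the survey \cite{Sh24} discusses the evidence and earlier claims in this direction. Some hypothesis is necessary, as we will see in Remark \ref{rem:24}. The verifications in \cite{DMS} depend on knowing $M_X$ explicitly, and such knowledge is rare.

We show here that a topological hypothesis suffices:
\begin{center}
\emph{If $X$ is not simply connected, then $\lambda$ has finite order in $\Pic(M_X)$.}
\end{center}
This is Theorem \ref{thm:torsion}. It confirms the prediction for all threefolds that admit discrete Wilson lines, and it shows that their coarse moduli spaces are quasi-affine. When $\pi_1(X)$ is finite and we mark a torsion line bundle of order $N$, the order of $\lambda$ divides a universal number $e(N)$ (Theorem \ref{thm:order}):
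\begin{equation}\label{eq:table}
\begin{array}{c|ccccc}
N & 2 & 3 & 4 & 5 & \geq 6\\ \hline
e(N) & 16 & 9 & 2 & 5 & 1
\end{array}
\end{equation}

Our second subject is the way these moduli spaces fit together. Reid's fantasy \cite{Re}, in the projective form studied by Gross \cite{Gr}, asks whether Calabi-Yau threefolds are connected to one another by degenerations and crepant resolutions. Conifold transitions preserve the fundamental group, so another mechanism is needed when $X=Y/G$ is a free quotient. Davies \cite{Da} found one: the action of $G$ may acquire a fixed point on a singular limit of $Y$, and resolving the quotient then makes $\pi_1$ smaller. He analyzed the resulting singularities and produced such limits by specializing explicit equations. The place of non-simply connected threefolds in the web is raised again in \cite{AGNT}.

We prove that such limits must exist, with no information about equations. If $h^{2,1}(X)\geq 21$, then \emph{every} $g\in G$ acquires a fixed point along a boundary divisor whose members have canonical singularities (Theorem \ref{thm:fixed}). For most non-cyclic groups the bound $21$ drops to $13$, $9$ or $5$. The resulting transition kills $g$ and loses at most one modulus (Theorem \ref{thm:transition}). For threefolds with enough moduli, this reduces the connectedness problem to the simply connected case (Corollary \ref{cor:web}). The examples of \cite{DMS} show that a lower bound on $h^{2,1}$ cannot be omitted.

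The closest earlier argument is due to Pappas \cite{Pa}. He applied Grothendieck-Riemann-Roch to a family of Enriques surfaces and its K3 cover, and so reproved Borcherds' theorem \cite{Bo} that their moduli space is quasi-affine. Theorem \ref{thm:torsion} rests on the same comparison of a family with an \'etale cover. The finite difference identity behind \eqref{eq:table} is a weak form of the cube structure on the determinant of cohomology \cite{Du}. At the boundary we use the relation between finite distance and canonical singularities, due to Wang and Tosatti \cite{Wa,To}, and the description of the limit Hodge structure by minimal log canonical centers, as in \cite{BFMT}. We prove the equivariant versions that we need.

\section{The moduli spaces}

\subsection{Notation and terminology}
We work over $\C$.
\begin{eqnarray*}
X &:=& \mbox{a smooth projective threefold with } \omega_X\cong\cO_X \mbox{ and } H^1(X,\cO_X)=0\\
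m &:=& h^{2,1}(X)\\
G &:=& \pi_1(X)\\
Y &:=& \mbox{the universal cover of } X, \mbox{ when } G \mbox{ is finite}\\
M_X &:=& \mbox{the connected moduli stack of } X \mbox{ with any chosen polarization}\\
L &:=& \mbox{a line bundle on } X \mbox{ of finite order } N\geq 2\\
M_X(L) &:=& \mbox{the connected moduli stack of the polarized pair } (X,L)\\
\lambda &:=& \mbox{the Hodge line bundle}
\end{eqnarray*}
The map $M_X(L)\to M_X$ is finite and \'etale. A \emph{singular Calabi-Yau threefold} is a normal projective threefold with at worst canonical singularities, trivial dualizing sheaf, and $H^1(\cO)=0$.

By Serre duality, the numbers $h^q(X,\cO_X)$ are $1,0,0,1$. If $G$ is finite the same holds for $Y$, so
\begin{equation}\label{eq:same}
H^*(Y,\cO_Y)=H^*(X,\cO_X).
\end{equation}
If $G$ is infinite, it is virtually abelian \cite{Be}, and $m\leq 11$ by \cite{OS}.

\subsection{More details: families}
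For a family $\pi:\cX\to S$ of Calabi-Yau threefolds, the only nonzero sheaves $R^q\pi_*\cO_{\cX}$ are $\cO_S$ for $q=0$ and $\lambda^{-1}$ for $q=3$. Thus
\begin{equation}\label{eq:det}
\det R\pi_*\cO_{\cX}\cong\lambda .
\end{equation}
The following standard device allows us to work over a variety.

\begin{lem}\label{lem:variety}
Let $M$ be $M_X$ or $M_X(L)$. There is a smooth quasi-projective variety $S$ with a map $S\to M$, such that $\Pic(M)\to\Pic(S)$ is injective and the family $\cX\to S$ has a section.
\end{lem}

\begin{proof}
The Hilbert scheme construction \cite{Vi95} gives $M=[H/PGL_n]$ with $H$ smooth and quasi-projective. Choose a representation of $PGL_n$ with an open subset $R$ on which the action is free with quasi-projective quotient, and whose complement has codimension at least two. Then $S_0=(H\times R)/PGL_n$ is a smooth quasi-projective variety with $\Pic(S_0)=\Pic(M)$ \cite{EG}. Let $S$ be the total space of the family over $S_0$. The diagonal is a section of the pulled back family, and $\Pic(S_0)\to\Pic(S)$ is injective by the projection formula.
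\end{proof}

\subsection{The plan}
We first show that an automorphism without fixed points imposes a relation in the Picard group of the base. For smooth families this relation says that $\lambda$ is torsion. We then extend the family across the boundary divisors at finite distance. The relation persists wherever a given $g\in G$ has no fixed point. On the other hand, $\lambda$ has positive volume, so a divisor representing it must have a component on which the periods vary maximally. Hodge theory will show that this component cannot lie at infinite distance.

\section{Automorphisms without fixed points}

Let $\pi:\cY\to S$ be a proper morphism of varieties with $S$ smooth, and let $g$ be an automorphism of $\cY$ over $S$ of finite order. For a $\langle g\rangle$-equivariant coherent sheaf $\cF$, put
\[
\ell_g(\cF):=\sum_q(-1)^q\sum_{\zeta}\zeta\, c_1\big((R^q\pi_*\cF)_\zeta\big)\ \in\ \Pic(S)\otimes\C ,
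\]
where the subscript denotes the $\zeta$-eigensheaf of $g$. This is additive in short exact sequences. The next lemma is a special case of the Lefschetz-Riemann-Roch theorem \cite{BFQ}. We give the short proof, since it matters that $\cY$ may be singular.

\begin{lem}\label{lem:lefschetz}
If $g$ has no fixed point on $\cY$, then $\ell_g(\cF)=0$ for all $\cF$.
\end{lem}

\begin{proof}
We use noetherian induction on the support $P$ of $\cF$. By additivity we may assume that $\cF$ is a sheaf on the reduced scheme $P$, and that $g$ permutes the components of $P$ transitively. The quotient of $\langle g\rangle$ that acts faithfully on $P$ is nontrivial, and it acts generically freely. Let $\chi$ be a nontrivial character of this quotient, so that $\chi(g)\neq1$.

By the normal basis theorem there is a rational function on $P$, nonzero on every component, which transforms by $\chi$. Multiplication by it identifies the equivariant sheaves $\cF\otimes\chi$ and $\cF$ on a dense invariant open subset of $P$. Their classes therefore differ by classes of sheaves with smaller support. By induction,
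\[
\chi(g)\,\ell_g(\cF)=\ell_g(\cF\otimes\chi)=\ell_g(\cF). \qedhere
\]
\end{proof}

Write $\delta(\cY)=c_1(\det R\pi_*\cO_{\cY})\in\Pic(S)\otimes\C$.

\begin{cor}\label{cor:mult}
If a finite group $Q$ acts freely on $\cY$ over $S$, and $\cY$ is projective over $S$, then $\delta(\cY)=|Q|\,\delta(\cY/Q)$.
\end{cor}

\begin{proof}
The direct images of $\cO_{\cY/Q}$ are the invariants in those of $\cO_{\cY}$. Orthogonality of characters gives $|Q|\,\delta(\cY/Q)=\sum_{g\in Q}\ell_g(\cO_{\cY})$. Only $g=1$ contributes.
\end{proof}

\section{Picard groups and Hodge bundles}

\subsection{Finite order}

\begin{thm}\label{thm:torsion}
Let $X$ be a Calabi-Yau threefold that is not simply connected. Then $\lambda$ has finite order in $\Pic(M_X)$.
\end{thm}

\begin{proof}
For a subgroup $K\subset G$ of finite index, let $X_K\to X$ be the corresponding cover. We claim that there are characteristic subgroups $K'\subsetneq K$ of finite index in $G$ for which the injection
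\[
H^*(X_K,\cO)\longrightarrow H^*(X_{K'},\cO)
\]
is an isomorphism. If $G$ is finite, take $K=G$ and $K'=1$, and use \eqref{eq:same}. If $G$ is infinite, it is finitely generated and virtually abelian, so it has an infinite descending chain of characteristic subgroups of finite index. Holomorphic forms on $X_K$ are parallel for a Ricci-flat metric, so $h^q(X_K,\cO)\leq\binom3q$. The cohomology therefore stabilizes along the chain, which proves the claim.

Take $\cX\to S$ as in Lemma \ref{lem:variety}. The section gives $\pi_1(\cX)=G\rtimes\pi_1(S)$. By taking norms, it is enough to prove that $\lambda$ is torsion on a finite \'etale cover of $S$. We may thus assume that $\pi_1(S)$ acts trivially on $G/K'$. The subgroups $K\rtimes\pi_1(S)$ and $K'\rtimes\pi_1(S)$ then define Galois covers $\cX_K$ and $\cX_{K'}$ of $\cX$.

By the claim, the structure sheaves of these two covers have the same higher direct images on $S$. Corollary \ref{cor:mult} and \eqref{eq:det} give
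\[
[G:K]\,c_1(\lambda)=\delta(\cX_K)=\delta(\cX_{K'})=[G:K']\,c_1(\lambda).
\]
So $\lambda$ vanishes in $\Pic(S)\otimes\C$, which means that it is torsion.
\end{proof}

\begin{cor}
If $X$ is not simply connected, the Weil-Petersson metric on $M_X$ has a global K\"ahler potential. The coarse moduli space is quasi-affine, and in particular contains no complete curve.
\end{cor}

\begin{proof}
Let $\Phi$ be a nowhere vanishing section of $\lambda^{\otimes k}$, with $k>0$. The Weil-Petersson form is the curvature of the Hodge norm on $\lambda$, so
\[
\mathcal K=-\tfrac1k\log\|\Phi\|^2
\]
is a potential. By a theorem of Viehweg \cite{Vi95} (see also \cite{BFMT}), a positive power of $\lambda$ descends to an ample line bundle on the coarse moduli space. The structure sheaf of that space is therefore ample.
\end{proof}

\subsection{The order}
A torsion line bundle gives an integral version of the argument.

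\begin{thm}\label{thm:order}
Suppose that $G$ is finite, and that $L\in\Pic(X)$ has order $N\geq2$. Then $\lambda^{\otimes e(N)}$ is trivial on $M_X(L)$, where $e(N)$ is given by \eqref{eq:table}.
\end{thm}

\begin{proof}
Take $\pi:\cX\to S$ as in Lemma \ref{lem:variety}, with $\dim S=s$. Since there is a section, the marking is represented by a line bundle $\cL$ on $\cX$ that is trivial along the section. Then $\cL^N\cong\cO_{\cX}$.

The bundles $L^k$ for $0\leq k<N$ are distinct summands of the direct image of $\cO_Y$. By \eqref{eq:same}, those with $k\neq0$ have no cohomology. The same is true on every fiber, so
\begin{equation}\label{eq:delta}
\det R\pi_*\cL^k\cong
\begin{cases}\lambda & \mbox{if } N\mid k,\\ \cO_S & \mbox{otherwise.}\end{cases}
\end{equation}

Filter the Grothendieck group of coherent sheaves on $\cX$ by dimension of support. Multiplication by $1-[\cL]$ lowers this filtration by one step. Hence $[\cL]^k(1-[\cL])^5$ is a combination of sheaves with support of dimension at most $(s+3)-5=s-2$. Their direct images are supported in codimension at least two in $S$, and so have trivial determinant.

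By \eqref{eq:delta}, it follows that $\lambda^{\otimes c}$ is trivial for every coefficient $c$ of $(1-x)^5$ in the ring $\Z[x]/(x^N-1)$. For $N=2,3,4,5$ this element is, respectively,
\[
16-16x,\qquad -9+9x^2,\qquad 6-6x+10x^2-10x^3,\qquad -5x+10x^2-10x^3+5x^4 .
\]
For $N\geq6$ its constant term is $1$. In each case the greatest common divisor of the coefficients is $e(N)$.
\end{proof}

Taking norms, the order of $\lambda$ on $M_X$ divides $d\cdot e(N)$, where $d$ is the degree of $M_X(L)\to M_X$. For example, if $G$ is finite and $H_1(X,\Z)=\Z/2$, then $\lambda^{\otimes16}$ is trivial on $M_X$.

\begin{rem}
Both proofs apply in any odd dimension $n\geq 3$ to manifolds with holonomy $SU(n)$, with $(1-x)^{n+2}$ in place of $(1-x)^5$. For elliptic curves the same calculation gives the numbers $4$, $3$, $1$ for $N=2$, $N=3$, $N\geq4$. These are the familiar orders of the Hodge bundle on the stacks $Y_1(N)$.
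\end{rem}

\subsection{Examples}
The values $e(5)=5$ and $e(3)=9$ are attained. To see this it suffices to find a polarized automorphism of $Y$ that commutes with $G$ and multiplies the three-form by a root of unity of that order.

\smallskip
\emph{Case $N=5$.} Let $Y$ be the Fermat quintic, with the free action $x_i\mapsto\zeta_5^ix_i$. The automorphism $x_0\mapsto\zeta_5x_0$ has the required property.

\smallskip
\emph{Case $N=3$.} Let $\xi$ be a primitive ninth root of unity and $\omega=\xi^3$. Let $C_0,C_1$ be general members of the pencil $x_0^3+x_1^3+x_2^3+a\,x_0x_1x_2$, and let $C_2=x_0^3+\omega x_1^3+\omega^2x_2^3$. Since $C_2$ misses the base points of the pencil, the three cubics have simple normal crossings. Therefore
\[
Y=\{y_0^3C_0+y_1^3C_1+y_2^3C_2=0\}\subset\PP^2\times\PP^2
\]
is smooth. The action $(x_i,y_i)\mapsto(\omega^ix_i,\omega^iy_i)$ is free on $Y$. It commutes with the automorphism $x_i\mapsto x_{i+1}$, $y_2\mapsto\xi y_2$, which preserves the equation and multiplies the three-form by $\xi$.

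\begin{rem}\label{rem:24}
Theorem \ref{thm:torsion} needs its hypothesis on $\pi_1$. Let $P$ be the space of pairs $(q,f)$ of forms of degrees $2$ and $4$ that cut out a smooth threefold in $\PP^5$. By \cite[Th\'eor\`eme 1.3]{Ben}, $P$ is the complement of an irreducible hypersurface $\Delta=0$ of bidegree $(716,1094)$. So $H^1(P,\C)$ is spanned by $d\log\Delta$. Replacing $(q,f)$ by $(aq,bf)$ divides the residue three-form $\Omega$ by $ab$. A flat connection $\nabla$ on $\lambda$ would give a closed form $\nabla\Omega/\Omega$ on $P$ restricting to $-da/a-db/b$ on these orbits. This is impossible, because $716\neq1094$.
\end{rem}

\section{Local geometry of the boundary}\label{sec:local}

From now on $G$ is finite.

\subsection{Semistable models}\label{sec:semistable}
Let $U$ be a smooth quasi-projective variety, and $Z=\{t=0\}$ a smooth irreducible divisor. Over $U\setminus Z$, suppose we have a smooth projective family of deformations of $X$, together with its fiberwise universal cover and the action of $G$. Assume that this cover extends to a projective morphism $f:\cW\to U$, with $\cW$ smooth and $E=f^*Z$ a reduced simple normal crossing divisor.

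We shrink $U$ around the generic point of $Z$ whenever convenient. In particular, all strata of $E$ are smooth over $Z$, the bundle $\omega_U$ is trivial, and $f_*\omega_{\cW/U}$ has a generator $\Omega$. This generator is $G$-invariant, and it generates the canonical extension of $\lambda$. We have
\[
\operatorname{div}\Omega=\sum_a k_aE_a,\qquad k_a\geq0,\qquad \min_a k_a=0 ,
\]
where the $E_a$ are the components of $E$. Call $E_a$ \emph{essential} if $k_a=0$. An \emph{essential stratum} is a component of an intersection of essential components. The \emph{depth} of $Z$ is the largest $j\in\{0,1,2,3\}$ such that $j+1$ essential components meet.

For $z\in Z$, let $H_z$ be the limit mixed Hodge structure on $H^3$ along a transversal disc, and $\Omega_z\in F^3H_z$ the value of $\Omega$. We will use Steenbrink's spectral sequence \cite{St},
\begin{equation}\label{eq:ss}
E_1^{-r,\,q+r}=\bigoplus_{k\geq\max(0,-r)}H^{q-r-2k}\big(E_z^{(r+2k+1)}\big)(-r-k),
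\end{equation}
which converges to the limit of $H^q$ and degenerates at $E_2$. Here $E_z^{(s)}$ is the disjoint union of the $s$-fold intersections in the fiber over $z$.

\begin{lem}\label{lem:hodge}
Let $j$ be the depth. Then $\Omega_z$ lies in $W_{3+j}$ and has nonzero image in $\Gr^W_{3+j}H_z$. Let $T_z$ be the smallest rational Hodge substructure whose complexification contains this image. For every essential stratum $\Sigma$ of dimension $3-j$ in the fiber over $z$, the Hodge structure $T_z(j)$ is isomorphic to the smallest rational Hodge substructure of $H^{3-j}(\Sigma)$ whose complexification contains the residue of $\Omega_z$.
\end{lem}

\begin{proof}
Over the disc, the four-form $(dt/t)\wedge\Omega$ has simple poles along the essential components and no other poles. In Steenbrink's complex it therefore lies in weight at most $3+j$. Its class in $E_1^{-j,\,3+j}$ is the collection $\rho$ of its residues on the essential strata of dimension $3-j$. Each residue is a nonzero holomorphic form, so $\rho$ has type $(3,j)$ and lies in $\ker d_1$.

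The incoming differential starts from Hodge structures twisted by at least $(-j-1)$, which have no part of type $(3,j)$. Hence the $(3,j)$-part of $\ker d_1$ injects into $\Gr^W_{3+j}H_z$. This proves the first assertion. Since $\dim F^3H_z=1$, it also shows that $\rho$ spans this $(3,j)$-part.

By semisimplicity, the smallest Hodge substructure of $\ker d_1$ containing $\rho$ is then simple. It maps isomorphically onto $T_z$, and injectively to the cohomology of each $\Sigma$.
\end{proof}

Thus $j=0$ exactly when the logarithm of monodromy kills $\Omega_z$. This is Wang's criterion \cite{Wa} for $Z$ to be at finite Weil-Petersson distance.

\begin{lem}\label{lem:mmp}
There is a projective model $\cV\to U$, equal to $\cW$ over $U\setminus Z$, with the following properties. The variety $\cV$ is $\Q$-factorial and terminal, and $\Omega$ generates $\omega_{\cV/U}$. The preimage $V$ of $Z$ is reduced, and $(\cV,V)$ is dlt. The strata of $V$ are exactly the birational transforms of the essential strata of $E$.
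\end{lem}

\begin{proof}
We have $K_{\cW}+E\sim\operatorname{div}\Omega$. This divisor is effective and vertical, and it omits a component of $E$. So it is very exceptional over $U$. By \cite[Theorem 1.8]{Bi}, the minimal model program with ample scaling for the dlt pair $(\cW,E)$ terminates with a model on which this divisor has been contracted. It is also a $K_{\cW}$-program, since $E$ is a pullback, and so $\cV$ is terminal.

Every step takes place inside the support of the transform of $\operatorname{div}\Omega$. The generic points of the essential strata are therefore untouched. Log discrepancies increase strictly over the locus that is modified, so $(\cV,V)$ has no other log canonical centers.
\end{proof}

\subsection{Depth zero}

\begin{prop}\label{prop:zero}
If $j=0$, then after shrinking $U$ the family of universal covers extends to a flat projective family $\pi:\cY\to U$ with an action of $G$ over $U$. Its fibers over $Z$ are singular Calabi-Yau threefolds, birational to the essential components of the fibers of $f$. Moreover $\Omega$ generates $\omega_{\cY/U}$, and the sheaves $R^q\pi_*\cO_{\cY}$ are $\cO_U,0,0,\lambda^{-1}$ with trivial action of $G$.
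\end{prop}

\begin{proof}
By Lemma \ref{lem:mmp}, the components of $V$ are disjoint. The fibers are connected, so $V$ is irreducible and $(\cV,V)$ is plt.

Choose a $G$-invariant, relatively ample effective divisor over $U\setminus Z$, and let $B$ be its closure in $\cV$. For small $\epsilon>0$ the pair $(\cV,\epsilon B)$ is klt, and $K_{\cV}+\epsilon B$ is big over $U$. Let $\cY$ be its ample model over $U$ \cite{BCHM}. The birational contraction $\cV\dashrightarrow\cY$ is an isomorphism over $U\setminus Z$. It cannot contract $V$, which is the only divisor over $Z$. So it is an isomorphism in codimension one.

It follows that the preimage $Y_Z\subset\cY$ of $Z$ is irreducible of multiplicity one, that $\Omega$ generates $\omega_{\cY/U}$, and that the map is crepant. Hence $\cY$ is Gorenstein, $\pi$ is flat after shrinking, and $(\cY,Y_Z)$ is plt. By adjunction $Y_Z$ is normal with canonical singularities, and so are its general fibers over $Z$.

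Let $\eta$ generate $\omega_U$. Since the pair is plt, $Y_Z$ is the only divisor over $\cY$ along which the $G$-invariant form $t^{-1}\eta\wedge\Omega$ has a pole. Each $g\in G$ therefore preserves $Y_Z$, and acts on $\cY$ by an isomorphism in codimension one. It also preserves the relatively ample transform of $B$, so it acts regularly.

Finally, the fibers are Du Bois, so the sheaves $R^q\pi_*\cO_{\cY}$ are locally free and commute with base change \cite{KK}. Their ranks and the action of $G$ can be read off over $U\setminus Z$. Relative duality identifies the last one with $\lambda^{-1}$.
\end{proof}

We also record a topological fact.

\begin{lem}\label{lem:sc}
Consider a flat projective family over a disc, with normal total space, reduced central fiber, and smooth simply connected fibers elsewhere. Then the central fiber is simply connected.
\end{lem}

\begin{proof}
After shrinking the disc, the total space retracts onto the central fiber. By normality, its fundamental group is a quotient of that of the complement of the central fiber. The latter group is generated by the boundary of a section through a smooth point of the central fiber, and this loop contracts in the total space.
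\end{proof}

\subsection{Depth one}

\begin{prop}\label{prop:one}
If $j=1$, then $\dim T_z\leq21$. Moreover:
\begin{enumerate}
\item[(i)] if $G$ has no cyclic subgroup of index at most two, then $\dim T_z\leq13$;
\item[(ii)] if $G$ contains $(\Z/3)^2$, then $\dim T_z\leq9$;
\item[(iii)] if $G$ contains $(\Z/p)^2$ for a prime $p\geq5$, then $\dim T_z\leq5$.
\end{enumerate}
\end{prop}

\begin{proof}
Replace $U$ by a curve transversal to $Z$ at $z$, and take $(\cV,V)$ from Lemma \ref{lem:mmp}. The minimal strata of $V$ are surfaces. On each of them, adjunction shows that the anticanonical class is effective. A resolution $\Sigma$ therefore has Kodaira dimension at most zero. It also carries a nonzero holomorphic two-form, the residue of $\Omega$. So $\Sigma$ is birational to a projective K3 surface or to an abelian surface. By Lemma \ref{lem:hodge}, $T_z(1)$ is its transcendental cohomology. This has dimension at most $21$ in the first case, and at most $5$ in the second.

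Now consider the dual graph of $V$. It is a tree, by Lemma \ref{lem:sc}. Each component $V_a$, together with its double surfaces, is a plt pair with trivial log canonical class. Such a pair has at most two boundary components \cite[Proposition 4.37]{Ko13}. So the graph is a chain, with two ends.

The components of $V$ are precisely the divisorial valuations $v$ with $v(t)=1$ along which $(dt/t)\wedge\Omega$ has a pole. Hence $G$ permutes them. The ends are those on which the three-form $\Omega|_{V_a}$ has a pole along exactly one divisorial valuation. A subgroup $G^+$ of index at most two therefore preserves an end $V_0$. It acts faithfully on $\C(V_0)$, because it fixes the uniformizer $t$. It preserves $\Omega|_{V_0}$, and with it the unique polar surface $\Sigma$ and the residue on $\Sigma$. The kernel $I$ of the action of $G^+$ on $\C(\Sigma)$ is the inertia group of a discrete valuation in characteristic zero, so $I$ is cyclic.

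We may assume that $\Sigma$ is a K3 surface. Then $G^+/I$ acts on it faithfully and symplectically. A symplectic automorphism of prime order $p$ has $p\leq7$, and for $p=2,3,5,7$ its invariants in $H^2$ have rank $14,10,6,4$ \cite{Ni}. These invariants contain both the transcendental cohomology and an ample class. In case (i) the group $G^+/I$ is nontrivial. In cases (ii) and (iii) it has an element of order $3$ or $p$, respectively. The bounds follow.
\end{proof}

\section{Global geometry of the boundary}

Assume $m>0$. Choose a smooth quasi-projective variety $S^\circ$ of dimension $m$, with a dominant generically finite map to $M_X$, over which the family has a section. As in the proof of Theorem \ref{thm:torsion}, we can arrange that the universal covers form a family $\cY^\circ\to S^\circ$ with an action of $G$. Let $S$ be a smooth projective compactification with simple normal crossing boundary $D=\sum D_i$.

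We apply semistable reduction in codimension one, using Kawamata's coverings (\cite{KKMS}, \cite[Theorem 17]{Ka}, \cite[\S6]{Vi83}). After a finite base change, $(S,D)$ is still of this kind, and near the generic point of each $D_i$ we are in the situation of Section \ref{sec:semistable}. In particular the local monodromies are unipotent. We keep the name $\lambda$ for the canonical extension to $S$, and write $j_i$ for the depth of $D_i$.

We use two standard facts about polarized variations of Hodge structure with unipotent local monodromy \cite{CKS,Ko87,FF}.
\begin{itemize}
\item The Chern numbers of a canonically extended Hodge bundle are the integrals of its Chern forms over the open part.
\item On the open stratum of $D_i$, the pieces $\Gr^W_k$ are polarizable variations with unipotent local monodromy. The graded pieces of the extended Hodge bundles restricted to $D_i$ are the canonical extensions of their Hodge bundles.
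\end{itemize}
By the first fact and the local Torelli theorem,
\begin{equation}\label{eq:big}
\lambda^m>0 .
\end{equation}

\begin{lem}\label{lem:rank}
If $\lambda^{m-1}\cdot D_i\neq0$, then the period map of the line spanned by $\Omega_z$ in $\Gr^W_{3+j_i}H_z$ has rank $m-1$ at a general point of $D_i$. For very general $z\in D_i$,
\[
h^{2,\,j_i+1}(T_z)\geq m-1 .
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:hodge} and the second fact, $\lambda|_{D_i}$ is the canonical extension of the top Hodge bundle of $\Gr^W_{3+j_i}$. The curvature form of that bundle is semipositive, and its null space is the kernel of the differential of the period map of the line. The first fact now gives the assertion about the rank.

Work on a polydisc in the open stratum of $D_i$, where the local system is constant. For a fixed rational subspace, being a Hodge substructure that contains $\Omega_z$ is an analytic condition on $z$. There are countably many rational subspaces. So for very general $z$, the subspace $T_z$ has this property on the whole polydisc. By Griffiths transversality, the differential then takes values in the $(2,j_i+1)$-part of $T_z$.
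\end{proof}

Now we come to the main theorem on degenerations.

\begin{thm}\label{thm:fixed}
Let $X$ be a Calabi-Yau threefold with finite fundamental group $G$, and let $m=h^{2,1}(X)$. Assume one of the following:
\begin{enumerate}
\item[(a)] $m\geq21$;
\item[(b)] $m\geq13$, and $G$ has no cyclic subgroup of index at most two;
\item[(c)] $m\geq9$, and $G$ contains $(\Z/3)^2$;
\item[(d)] $m\geq5$, and $G$ contains $(\Z/p)^2$ for a prime $p\geq5$;
\item[(e)] $m\geq3$, and no one-parameter degeneration in $M_X$ has a monodromy logarithm on $H^3$ of square zero and rank $m+1$.
\end{enumerate}
Let $g\in G$, $g\neq1$. Then there are a smooth variety $U$ of dimension $m$, a smooth irreducible divisor $Z\subset U$, and a flat projective family $\cY\to U$ with an action of $G$ over $U$, such that:
\begin{enumerate}
\item[(1)] over $U\setminus Z$ the action is free, and the quotient family defines a dominant map to $M_X$;
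\item[(2)] for every $z\in Z$, the fiber $Y_z$ is a singular Calabi-Yau threefold on which $g$ has a fixed point;
\item[(3)] the period map of the three-forms of the $Y_z$ has generic rank $m-1$ on $Z$.
\end{enumerate}
\end{thm}

\begin{proof}
We first show that
\begin{equation}\label{eq:null}
\lambda^{m-1}\cdot D_i=0\qquad\mbox{whenever } j_i>0 .
\end{equation}
Suppose not, and apply Lemma \ref{lem:rank}. If $j_i=3$ then $h^{2,4}(T_z)=0$, and if $j_i=2$ then $h^{2,3}(T_z)=h^{3,2}(T_z)=1$. Both are impossible, since $m\geq3$. So $j_i=1$, and
\[
\dim T_z=h^{2,2}(T_z)+2\geq m+1 .
\]
In cases (a)--(d) this contradicts Proposition \ref{prop:one}. For (e), note that $T_z$ lies in the $G$-invariant part of $\Gr^W_4H_z$. The invariant part of $H_z$ is the limit of $H^3(X)$ and has dimension $2m+2$. Its pieces of weights $4$ and $2$ have equal dimension, at least $m+1$, so they exhaust it. The monodromy logarithm then has square zero and rank $m+1$, contrary to (e). This proves \eqref{eq:null}.

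Next, apply Proposition \ref{prop:zero} near the generic point of each $D_i$ of depth zero, on a neighborhood that meets no other boundary component. These families glue with $\cY^\circ$. We obtain an open set $S^+\subset S$, containing $S^\circ$ and those generic points, and a proper equivariant family $\pi:\cY^+\to S^+$.

Let $F\subset S^+$ be the image of the fixed locus of $g$. It is closed and contained in $D$. Over $S^+\setminus F$, Lemma \ref{lem:lefschetz} and Proposition \ref{prop:zero} give
\[
0=\ell_g(\cO_{\cY^+})=c_1(\lambda)\quad\mbox{in }\Pic(S^+\setminus F)\otimes\C .
\]
Hence on $S$ there is a linear equivalence
\[
k\lambda\sim\sum b_iD_i,\qquad k>0,
\]
in which every $D_i$ that appears either has positive depth or has its generic point in $F$.

Intersect with $\lambda^{m-1}$. The left side is positive by \eqref{eq:big}, and the divisors of positive depth contribute nothing by \eqref{eq:null}. So some $D_i$ has depth zero, has its generic point in $F$, and satisfies $\lambda^{m-1}\cdot D_i\neq0$. Take $U$ to be a small neighborhood of its generic point. Properties (1) and (2) hold by construction, and (3) follows from Lemmas \ref{lem:hodge} and \ref{lem:rank}.
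\end{proof}

\begin{rem}\label{rem:three}
The conclusion can fail for $m=3$. The family (1-1) of \cite{DMS} has Hodge numbers $(27,3)$ and fundamental group $\Z/2$. Its moduli are those of three elliptic curves. In a degeneration at finite distance the three curves stay smooth, so after base change there is a smooth limit. Every limit that is a singular Calabi-Yau threefold is birational to this one, and so still has fundamental group $\Z/2$ by \cite{Ta}. By the calculation of $\pi_1$ in the next section, the involution has no fixed point on its cover.
\end{rem}

\section{Crepant resolutions and the fundamental group}

By a \emph{geometric transition} from $X$ to a smooth Calabi-Yau threefold $X'$ we mean a diagram
\[
X\ \rightsquigarrow\ X_0\ \longleftarrow\ \widetilde X\ \rightsquigarrow\ X' .
\]
Here $X_0$ is a singular Calabi-Yau threefold that is a flat projective limit of deformations of $X$. The map $\widetilde X\to X_0$ is a projective crepant partial resolution with terminal singularities, and $X'$ is a smoothing of $\widetilde X$. The last step is needed only if $\widetilde X$ is singular.

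\begin{thm}\label{thm:transition}
Under the hypotheses of Theorem \ref{thm:fixed}, there is a geometric transition from $X$ to a smooth projective Calabi-Yau threefold $X'$ with
\[
\pi_1(X')\cong G/G_0,\qquad h^{2,1}(X')\geq h^{2,1}(X)-1,
\]
where $G_0$ is a normal subgroup containing $g$.
\end{thm}

\begin{proof}
Take the family constructed in Theorem \ref{thm:fixed} and a very general $z\in Z$. Put $X_0=Y_z/G$. This is a fiber of the flat family $\cY/G\to U$.

An element of $G$ acting trivially on $Y_z$ would act trivially on the tangent space of $\cY$ at a smooth point of $Y_z$, and hence on $\cY$. So $G$ acts faithfully on $Y_z$. It preserves a generator of $\omega_{Y_z}$, so no nontrivial element fixes a divisor pointwise. Thus $Y_z\to X_0$ is \'etale in codimension one, $\omega_{X_0}$ is trivial, and $X_0$ is klt. It follows that $X_0$ is a singular Calabi-Yau threefold.

By Lemma \ref{lem:sc}, applied to a transversal disc, $Y_z$ is simply connected. Armstrong's theorem \cite{Ar} gives $\pi_1(X_0)=G/G_0$, where $G_0$ is generated by the elements that have a fixed point on $Y_z$. In particular $g\in G_0$.

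Let $\widetilde X\to X_0$ be a projective crepant $\Q$-factorial terminalization \cite{BCHM}. Resolving klt singularities does not change the fundamental group \cite{Ta}, so $\pi_1(\widetilde X)=\pi_1(X_0)$. The singularities of $\widetilde X$ are Gorenstein and terminal, hence isolated rational hypersurface singularities. By \cite[Theorem 1.3]{NS}, a $\Q$-factorial Calabi-Yau threefold with such singularities has a smoothing $X'$. The smoothing is projective, because $H^2(\widetilde X,\cO)=0$. Up to homotopy, $\widetilde X$ is obtained from $X'$ by collapsing the Milnor fibers. These are simply connected, so $\pi_1(X')=\pi_1(\widetilde X)=G/G_0$.

It remains to count moduli. By Lemma \ref{lem:hodge} and Proposition \ref{prop:zero}, $T_z$ is the simple Hodge substructure containing the three-form in $H^3$ of a resolution of $Y_z$. Pullback by a generically finite map is injective, so the same description holds with $\widetilde X$ in place of $Y_z$.

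Take a semistable model of the smoothing of $\widetilde X$. One component of its central fiber is birational to $\widetilde X$, so $T_z$ is a substructure of the term $E_1^{0,3}$ of \eqref{eq:ss}. The adjacent terms are $H^1(E^{(2)})(-1)$ and $H^3(E^{(2)})$, and neither has a part of type $(3,0)$. Being simple, $T_z$ therefore survives in $\Gr^W_3$ of the limit of $H^3(X')$. By Lemma \ref{lem:rank},
\[
h^{2,1}(X')\geq h^{2,1}(T_z)\geq m-1. \qedhere
\]
\end{proof}

\begin{cor}\label{cor:web}
Let $X$ be a Calabi-Yau threefold whose fundamental group is normally generated by $r$ elements. If $h^{2,1}(X)\geq20+r$, then a chain of at most $r$ geometric transitions joins $X$ to a simply connected smooth projective Calabi-Yau threefold.
\end{cor}

\begin{proof}
The group is finite, since $h^{2,1}(X)>11$. If it is nontrivial, apply Theorem \ref{thm:transition} in case (a) to a nontrivial normal generator. Then $\pi_1(X')$ is normally generated by $r-1$ elements, and $h^{2,1}(X')\geq20+(r-1)$. We conclude by induction on $r$.
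\end{proof}

\section{Open problems}

We do not know the best bound in case (a) of Theorem \ref{thm:fixed}. By Remark \ref{rem:three} it lies between $4$ and $21$. The proof shows that an exception with $m\geq3$ must have a boundary divisor along which the entire limit of $H^3(X)$ is made of two copies of the transcendental cohomology of a K3 or abelian surface. Can these threefolds be classified?

Our argument produces a fixed point but does not determine the singularity there. Can the divisor $Z$ always be chosen so that this point is a node of $Y_z$, as in the hyperconifold examples of \cite{Da}? For $g$ of large prime order, resolving such a point creates many divisors. It would be interesting to use this to bound the primes that divide $|\pi_1(X)|$.

Among simply connected threefolds, $\lambda$ may have finite order, as in \cite{DMS}, or infinite order, as in Remark \ref{rem:24}. What distinguishes the two cases? In particular, does torsion in $H^3(X,\Z)$ force $\lambda$ to have finite order, as torsion in $H^2(X,\Z)$ does?

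\begin{thebibliography}{KKMS}

\bibitem[AGNT]{AGNT} L. Anderson, J. Gray, R. Nally, W. Taylor, \emph{An elliptic approach to Reid's fantasy}, arXiv:2606.08427.

\bibitem[Ar]{Ar} M. A. Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. 64 (1968).

\bibitem[BFMT]{BFMT} B. Bakker, S. Filipazzi, M. Mauri, J. Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture}, arXiv:2508.19215.

\bibitem[BFQ]{BFQ} P. Baum, W. Fulton, G. Quart, \emph{Lefschetz-Riemann-Roch for singular varieties}, Acta Math. 143 (1979).

\bibitem[Be]{Be} A. Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).

\bibitem[Ben]{Ben} O. Benoist, \emph{Degr\'es d'homog\'en\'eit\'e de l'ensemble des intersections compl\`etes singuli\`eres}, Ann. Inst. Fourier 62 (2012), arXiv:1009.0704.

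\bibitem[Bi]{Bi} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES 115 (2012), arXiv:1104.4981.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Bo]{Bo} R. Borcherds, \emph{The moduli space of Enriques surfaces and the fake monster Lie superalgebra}, Topology 35 (1996).

\bibitem[CKS]{CKS} E. Cattani, A. Kaplan, W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).

\bibitem[Da]{Da} R. Davies, \emph{Quotients of the conifold in compact Calabi-Yau threefolds, and new topological transitions}, Adv. Theor. Math. Phys. 14 (2010), arXiv:0911.0708.

\bibitem[DMS]{DMS} R. Donagi, M. Macerato, E. Sharpe, \emph{On the global moduli of Calabi-Yau threefolds}, Asian J. Math. 26 (2022), arXiv:1707.05322.

\bibitem[Du]{Du} F. Ducrot, \emph{Cube structures and intersection bundles}, J. Pure Appl. Algebra 195 (2005).

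\bibitem[EG]{EG} D. Edidin, W. Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).

\bibitem[FF]{FF} O. Fujino, T. Fujisawa, \emph{Variations of mixed Hodge structure and semipositivity theorems}, Publ. RIMS 50 (2014).

\bibitem[GH+]{KS} J. Gomis, P.-S. Hsin, Z. Komargodski, A. Schwimmer, N. Seiberg, S. Theisen, \emph{Anomalies, conformal manifolds, and spheres}, JHEP 03 (2016) 022.

\bibitem[Gr]{Gr} M. Gross, \emph{Deforming Calabi-Yau threefolds}, Math. Ann. 308 (1997).

\bibitem[Ka]{Ka} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Ko87]{Ko87} J. Koll\'ar, \emph{Subadditivity of the Kodaira dimension: fibers of general type}, Adv. Stud. Pure Math. 10 (1987).

\bibitem[Ko13]{Ko13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

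\bibitem[KK]{KK} J. Koll\'ar, S. Kov\'acs, \emph{Log canonical singularities are Du Bois}, J. Amer. Math. Soc. 23 (2010).

\bibitem[NS]{NS} Y. Namikawa, J. Steenbrink, \emph{Global smoothing of Calabi-Yau threefolds}, Invent. Math. 122 (1995).

\bibitem[Ni]{Ni} V. Nikulin, \emph{Finite automorphism groups of K\"ahler K3 surfaces}, Trans. Moscow Math. Soc. 38 (1980).

\bibitem[OS]{OS} K. Oguiso, J. Sakurai, \emph{Calabi-Yau threefolds of quotient type}, Asian J. Math. 5 (2001).

\bibitem[Pa]{Pa} G. Pappas, \emph{Grothendieck-Riemann-Roch and the moduli of Enriques surfaces}, Math. Res. Lett. 15 (2008).

\bibitem[Re]{Re} M. Reid, \emph{The moduli space of 3-folds with $K=0$ may nevertheless be irreducible}, Math. Ann. 278 (1987).

\bibitem[Sh19]{Sh19} E. Sharpe, \emph{Categorical equivalence and the renormalization group}, arXiv:1903.02880.

\bibitem[Sh24]{Sh24} E. Sharpe, \emph{An overview of Bagger-Witten line bundles}, arXiv:2412.09198.

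\bibitem[St]{St} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).

\bibitem[Ta]{Ta} S. Takayama, \emph{Local simple connectedness of resolutions of log-terminal singularities}, Internat. J. Math. 14 (2003).

\bibitem[To]{To} V. Tosatti, \emph{Families of Calabi-Yau manifolds and canonical singularities}, Int. Math. Res. Not. (2015).

\bibitem[Vi83]{Vi83} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. 1 (1983).

\bibitem[Vi95]{Vi95} E. Viehweg, \emph{Quasi-projective moduli for polarized manifolds}, Springer, 1995.

\bibitem[Wa]{Wa} C.-L. Wang, \emph{On the incompleteness of the Weil-Petersson metric along degenerations of Calabi-Yau manifolds}, Math. Res. Lett. 4 (1997).

\end{thebibliography}

\end{document}
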